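```latex
\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BA}{\mathbb A}\newcommand{\BM}{\mathbb M}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BV}{\mathbb V}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}\newcommand{\CE}{\mathcal E}\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}\newcommand{\CO}{\mathcal O}\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\sS}{\mathscr S}\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathsf G}\newcommand{\sJ}{\mathsf J}
\newcommand{\Ql}{\overline{\BQ}_\ell}\newcommand{\Zl}{\overline{\BZ}_\ell}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\et}{\textup{\'et}}
\newcommand{\gys}{\mathrm{gys}}\newcommand{\res}{\mathrm{res}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\lra}{\longrightarrow}
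\DeclareMathOperator{\Spd}{Spd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the modularity of special cycles on local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix a $p$-adic field $F$ and a completed algebraic closure $C$ of $F$. A local Shimura datum $(G,b,\{\mu\})$ over $F$ determines a tower $\{\BM_K\}$ of rigid spaces over $C$, with commuting actions of $G(F)$ and of the $\sigma$-centralizer $J$ of $b$, cf.~\cite{RZ1,RV,SW}. Drinfeld's coverings of the $p$-adic half space \cite{D} are one example. In \cite{RZ2}, Rapoport and Zink compare Drinfeld's space with its twists by central cocharacters. On the generic fiber they follow an argument of Scholze, which reads the tower as a space of modifications of vector bundles on the Fargues--Fontaine curve. They also observe that, outside the cases of Drinfeld and of Lubin--Tate, hardly any of the integral models is known explicitly.

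What one does have, for unitary and orthogonal groups, is a supply of explicit subvarieties. Let $G$ be the group of a hermitian or quadratic space $V$, and let $b$ be basic. (The unitary Rapoport--Zink towers are brought into this form by a central twist of the kind just mentioned.) Then $J$ is the group of a second space $\BV$ of the same dimension. A tuple $x\in\BV^r$ and a Schwartz function $\phi$ on $V^r$ define a \emph{special cycle} $Z(x,\phi)$ on the tower. It is the locus where $x$ lies in the Hodge filtration, weighted by the value of $\phi$ on the \'etale realization of $x$. These are the local versions of Kudla's weighted cycles \cite{Ku}, and they include the generic fibers of the Kudla--Rapoport cycles \cite{KR}.

On a Shimura variety, the classes of the special cycles are the Fourier coefficients of a modular form, and they realize the global theta correspondence. This is the theory of Kudla and Millson \cite{KM}. The purpose of this paper is to prove its counterpart for local Shimura varieties. There are two results.

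The first is that
\begin{equation}\label{intro}
 \phi\longmapsto\big(x\mapsto [Z(x,\phi)]\big)
\end{equation}
\emph{intertwines the Weil representation of $V$ with the Weil representation of $\BV$}. This holds at every level and in every signature, for every $p$, with no condition on ramification, and with torsion coefficients. It also holds for any other basic local Shimura datum, with $V$ the Lie algebra of $G$.

The second result is a converse. For unitary groups of signature $(1,n-1)$ and for orthogonal groups, we show that on the supercuspidal part in the middle degree the special cycles satisfy \emph{no other linear relations}. In particular, if a supercuspidal representation has supercuspidal theta lifts $\pi$ to $G(F)$ and $\rho$ to $J$, then $\pi\boxtimes\rho^\vee$ occurs in the span of the special cycles. The $L$-parameter of such a $\pi$ has a one-dimensional summand (comp.~\cite{GI}), so the Kottwitz conjecture \cite{RV} leads one to expect Tate classes in this part of the cohomology. Here such classes are produced by explicit cycles.

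Local modularity was discovered by Li and Zhang \cite{LZ1,LZ2}, and it is a main step in their proof of the Kudla--Rapoport conjecture. They treat special divisors and their intersections at self-dual level, by computing on the Deligne--Lusztig varieties in the special fiber. Variants for certain cycles at maximal parahoric level and on Kr\"amer models are due to Z.~Zhang \cite{Z} and to He, Li, Shi and Yang \cite{HLSY}. At deeper level there is no explicit special fiber on which to compute. Our proofs use neither integral models nor Shimura varieties. Accordingly, our results concern the generic fiber, and we make no assertion about vertical components on models with bad reduction.

Several ideas come from elsewhere. That modularity should follow from a sheaf-theoretic Fourier transform is an idea of Feng, Yun and Zhang \cite{FYZ}, who work with shtukas over global function fields. The Fourier kernel used here is that of Ramero \cite{Ra}, which Ansch\"utz and Le Bras \cite{AL} have placed on the Fargues--Fontaine curve. Proposition~\ref{composite} is modelled on the behavior of theta sheaves under Hecke operators in the work of Lysenko \cite{Ly}, and section~\ref{s:boundary} is a version of Boyer's trick \cite{Bo}.

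The paper is arranged as follows. Section~\ref{s:main} contains the definitions and the statements. In section~\ref{s:cycle} we promote \eqref{intro} to a morphism of complexes of sheaves on the flag variety. In section~\ref{s:fourier} we prove that this morphism commutes with the Fourier transform, which gives the first result. Section~\ref{s:boundary} deals with the complement of the period domain, and section~\ref{s:cusp} proves the second result.

\section{Formulation of the main results}\label{s:main}

We fix a prime $\ell\neq p$, an isomorphism $\Ql\simeq\mathbb C$, and a non-trivial smooth character $\psi\colon F\to\Zl^\times$. Unless other coefficients are indicated, they are $R=\Zl/\ell^m$ for some $m\geq1$. We work over $C$ and trivialize all Tate twists. For a locally profinite set $Y$ we write $\sS(Y)$ for the module of locally constant functions $Y\to R$ with compact support, and $\sS(Y,M)$ for such functions with values in $M$. Since $p$ is invertible in $\Zl$, Haar measures can be taken with values in $\Zl$.

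Quadratic spaces $(V,q)$ over $F$ are non-degenerate, and $(v,v')=q(v+v')-q(v)-q(v')$. A hermitian space $(V,h)$ over a quadratic field extension $F'/F$ is regarded as a quadratic space through $q(v)=h(v,v)$. With the self-dual measure we put
\[
 \sF_V\phi(v)=\int_V\phi(v')\,\psi((v,v'))\,dv' .
\]
If $\psi(q)$ denotes multiplication by $\psi\circ q$ and $\gamma(V)$ is the Weil index, then by \cite{We}
\begin{equation}\label{weil}
 \sF_V^2\phi(v)=\phi(-v),\qquad \big(\sF_V\circ\psi(q)\big)^3=\gamma(V).
\end{equation}

Let $r\geq 1$. In the quadratic case let $H_r$ be $\mathrm{Sp}_{2r}(F)$ if $\dim V$ is even, and its metaplectic double cover if $\dim V$ is odd. In the hermitian case let $H_r=\mathrm U(r,r)$, and fix a splitting character of $F'^\times$ of finite order, depending only on $\dim V$, cf.~\cite{Ku2}. The Weil representation $\omega_V$ of $H_r$ on $\sS(V^r)$ commutes with the linear action of the isometry group of $V$. We will use the following description.
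\begin{itemize}
\item[(W)] The group $H_r$ is generated by the unipotent radical $N$ of the Siegel parabolic, by $wNw^{-1}$ for a Weyl element $w$, and in the hermitian case by the Levi factor $\mathrm{GL}_r(F')$. An element of $N$ acts through multiplication by a locally constant function of the Gram matrix. The element $w$ acts by a scalar multiple of $\sF_{V^r}$. The Levi factor acts by linear substitutions, twisted by a character which depends only on $\dim V$.
\end{itemize}

Now let $(G,b,\{\mu\})$ be a local Shimura datum over $F$ with $b$ basic.

\begin{definition}
A quadratic, resp.\ hermitian, \emph{representation of type $a$} is a quadratic, resp.\ hermitian, space $V$ with an algebraic action of $G$ by isometries, subject to two conditions. The Newton cocharacter of $b$ acts trivially on $V$, and $\mu$ acts on $V\otimes_FC$ with weights in $\{-1,0,1\}$, the weight $1$ having multiplicity $a$.
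\end{definition}

For such a $V$, the space $\BV=(V\otimes_F\breve F)^{b\sigma=1}$ is quadratic, resp.\ hermitian, of the same dimension as $V$, and $J$ acts on it by isometries.

\begin{examples}\label{ex}
(i) $G=\mathrm U(V)$ and $\mu=(1^{(a)},0^{(n-a)})$, for any hermitian space $V$ of dimension $n$. The type is $a$.

(ii) $G=\mathrm{SO}(V)$ with $n=\dim V\geq3$, and $\mu=(1,0,\dots,0,-1)$. The type is $1$.

(iii) Any basic datum, and $V=\operatorname{Lie}G$ with an invariant form. The type is $\dim\BM_K$.
\end{examples}

Let $\Fl$ be the flag variety of the datum over $C$, and $\Omega\subset\Fl$ the admissible locus. The space $\BM_\infty=\varprojlim\BM_K$ is a $G(F)$-torsor over $\Omega$. The Hodge filtration is given by a totally isotropic subbundle $l\subset\BV\otimes_F\CO_{\Fl}$ of rank $a$, and we put
\[
 L=(\BV\otimes_F\CO_\Fl)/l^\perp\simeq l^\vee .
\]
An element $x\in\BV^r$ defines a section $\bar x$ of $L^r$. Let $Z(x)\subset\BM_\infty$ be its zero locus. Over $Z(x)$ the tuple $x$ has an \'etale realization, which is a continuous map $x_\et\colon|Z(x)|\to V^r$ (see section~\ref{s:cycle}).

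\begin{definition}\label{defcycle}
For $\phi\in\sS(V^r)$, the class $[Z(x,\phi)]\in H^{2ar}(\BM_\infty,R)$ is the image of $\phi\circ x_\et\in H^0(Z(x),R)$ under the top Chern class of $L^r$, localized by the section $\bar x$.
\end{definition}

If $\phi$ is $K$-invariant, this class is defined on $\BM_K$. If the zero locus has codimension $ar$, it is the cycle class of a weighted sum of its components.

\begin{theorem}\label{mainA}
Let $V$ be a quadratic or hermitian representation of type $a$, and let $U\subset\BM_\infty$ be a quasi-compact open subset. Then $\theta(\phi)(x)=[Z(x,\phi)]|_U$ defines a map
\[
 \theta\colon\sS(V^r)\lra\sS\big(\BV^r,H^{2ar}(U,R)\big),
\]
and $\theta\circ\omega_V(h)=\omega_\BV(h)\circ\theta$ for all $h\in H_r$. Moreover, on $U$,
\begin{equation}\label{poisson}
 [Z(x,\sF_{V^r}\phi)]=\frac{\gamma(V^r)}{\gamma(\BV^r)}\int_{\BV^r}[Z(x',\phi)]\,\psi((x,x'))\,dx' .
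\end{equation}
\end{theorem}

We pass to characteristic zero by setting
\[
 H^i(\BM_\infty,\Ql)=\Big(\varprojlim_{U,\,m}H^i(U,\Zl/\ell^m)\Big)[1/\ell];
\]
comp.\ Remark~\ref{usual}. Let $\omega_\BV^\vee$ be the action on $\sS(\BV^r,\Ql)$ which is dual to $\omega_\BV$ under integration. By Theorem~\ref{mainA}, the rule $\phi\otimes\phi'\mapsto\int\phi'(x)[Z(x,\phi)]\,dx$ defines a $G(F)\times J$-equivariant map on coinvariants,
\[
 \Theta\colon\big(\omega_V\otimes\omega_\BV^\vee\big)_{H_r}\lra H^{2ar}(\BM_\infty,\Ql).
\]

The second theorem concerns the following two cases. In both, $a=1$ and $\dim\BM_K=2r$.
\begin{itemize}
\item[(U)] Example \ref{ex}\,(i), with $n=2r+1$. Here $\Fl=\BP^{2r}$.
\item[(O)] Example \ref{ex}\,(ii), with $n=2r+2$. Here $\Fl$ is a quadric.
\end{itemize}
We write $\sG$ and $\sJ$ for the full isometry groups of $V$ and $\BV$. In case (O) we replace $\BM_\infty$ by the induced $\sG$-torsor over $\Omega$. It consists of two copies of the original space and carries an action of $\sG\times\sJ$.

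Let $\tau$ be an irreducible supercuspidal representation of $H_r$. The $\tau$-isotypic part of $\sS(V^r,\Ql)$ is a direct summand of the form $\vartheta_V(\tau)\otimes\tau$, and the \emph{theta lift} $\vartheta_V(\tau)$ is an irreducible representation of $\sG$ or zero, cf.~\cite[Ch.~3, IV.4]{MVW}.

\begin{theorem}\label{mainB}
In the cases {\rm(U)} and {\rm(O)}, let $\tau$ be an irreducible supercuspidal representation of $H_r$ such that $\pi=\vartheta_V(\tau)$ and $\rho=\vartheta_\BV(\tau)$ are non-zero and supercuspidal. Then $\Theta$ restricts to an injection
\[
 \pi\boxtimes\rho^\vee\hookrightarrow H^{2r}(\BM_\infty,\Ql).
\]
\end{theorem}

\begin{corollary}\label{only}
In the cases {\rm(U)} and {\rm(O)}, the map $\Theta$ is injective on the $\sG\times\sJ$-supercuspidal part of $(\omega_V\otimes\omega_\BV^\vee)_{H_r}$.
\end{corollary}

The smallest instance of (O) involves Drinfeld's space. Let $V$ be the quaternion division algebra over $F$ with its norm form, so that $\BV=\mathrm M_2(F)$. Then $\Omega$ is a product of two $p$-adic half planes, and for $x\in\mathrm{GL}_2(F)$ the cycle $Z(x)$ lies over the graph of $x$.

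\section{The cycle map}\label{s:cycle}

We use the \'etale cohomology of diamonds \cite{S}. In this section and the next, $S$ is a locally spatial diamond over $\Spd C$. For a space $Y$ over $S$ we write $R\Gamma_c(Y/S,-)$ for the direct image with compact support. It satisfies base change and the projection formula, and it commutes with direct sums \cite[\S22]{S}. For a closed subspace $Z$ we write $R_Z$ for the constant sheaf on $Z$, extended by zero.

Let $L$ be a vector bundle of rank $a$ on (the untilt of) $S$, identified with its total space. There is a trace isomorphism $\tr_L\colon R\Gamma_c(L/S,R)[2a]\to R$, which identifies the dualizing complex of $L/S$ with $R[2a]$, cf.~\cite[Ch.~7]{Hu}, \cite[\S24]{S}. Hence the zero section has a Gysin morphism $\gys\colon R_{0}\to R[2a]$ on $L$, and
\begin{equation}\label{trgys}
 \tr_L\circ R\Gamma_c(L/S,\gys)=\id .
\end{equation}
Both $\tr_L$ and $\gys$ are compatible with base change and with linear isomorphisms, and $\tr_L$ is invariant under translations. For a map $s\colon Y\to L$ with zero locus $Z$, the pull-back $s^*\gys\colon R_Z\to R[2a]$ is the localized top Chern class. The composites of $\gys$ with the restriction $R\to R_0$, in either order, are multiplication by the Euler class $e(L)\in H^{2a}(S,R)=H^{2a}(L,R)$.

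For a perfectoid space $T$ over $S$, let $X_T$ be the relative Fargues--Fontaine curve for $F$. Let $\infty\subset X_T$ be the divisor given by the untilt, and $\xi$ a local equation for it. For a vector bundle $\CE$ on $X_S$ let $\CB(\CE)$ be the sheaf $T\mapsto H^0(X_T,\CE)$. We need three facts from \cite[II.2]{FS}.
\begin{itemize}
\item $\CB(\CE)$ is a locally spatial diamond, partially proper and of finite dimension over $S$.
\item If $\CE$ is semistable of slope $0$ at all geometric points, then it is pro-\'etale locally trivial, $\CB(\CE)$ is an $F$-local system, and $H^1(X_T,\CE)$ vanishes pro-\'etale locally on $T$.
\item Over a geometric point, $\CB(\CO(1/j))$ is a perfectoid open disc for every $j\geq1$.
\end{itemize}
We put
\[
 \sS(\CE)=R\Gamma_c(\CB(\CE)/S,R).
\]
For $\CE=\BV\otimes_F\CO$ this is the constant sheaf with value $\sS(\BV)$.

\begin{definition}\label{defmod}
Let $\BV$ be a quadratic space and $\CE_1=\BV\otimes_F\CO$. A \emph{modification of type $a$} over $S$ is a vector bundle $\CE_0$ on $X_S$, identified with $\CE_1$ away from $\infty$, such that locally for the $v$-topology the completions along $\infty$ have the form
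\[
 \widehat\CE_1=M_1\oplus M_0\oplus M_{-1},\qquad \widehat\CE_0=\xi^{-1}M_1\oplus M_0\oplus\xi M_{-1}.
\]
Here $M_{\pm1}$ are totally isotropic of rank $a$, and $M_0=(M_1\oplus M_{-1})^\perp$. The modification is \emph{admissible} if $\CE_0$ is semistable at all geometric points.
\end{definition}

The quadratic form of $\CE_1$ extends to a non-degenerate form on $\CE_0$, so $\CE_0$ has degree $0$. In the admissible case $\CV=\CB(\CE_0)$ is a local system of quadratic spaces. The sheaf $\sS(\CE_0)$ then has stalks $\sS(\CV_s)$, and it carries operators $\sF_\CV$ and $\psi(q)$.

A representation $V$ of type $a$ gives a modification of type $a$ over $\Fl$, with $l=M_1/\xi M_1$. Indeed, $\Fl$ parametrizes minuscule modifications of the $G$-bundle $\CE_b$, and we take the vector bundles associated with $V$. The subset $\Omega$ is the locus where the modified $G$-bundle is trivial, and $\BM_\infty$ is the torsor of its trivializations \cite[\S\S23--24]{SW}. So over $\Omega$ the modification is admissible, and $\CV$ is the local system attached to $V$.

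The sheaves $\CE^-=\CE_0\cap\CE_1$ and $\CE^+=\CE_0+\CE_1$ are mutually dual vector bundles. The quotients
\[
 L=\CE_1/\CE^-=\CE^+/\CE_0,\qquad L'=\CE_0/\CE^-=\CE^+/\CE_1
\]
are vector bundles of rank $a$ on the untilt, and the bilinear form induces a perfect pairing
\begin{equation}\label{pairing}
 L\times_SL'\lra\CO(\infty)/\CO .
\end{equation}
The line bundle on the right comes from $\Spd C$, so $L'\simeq L^\vee$. Over $\Fl$ the bundle $L$ is the one of section~\ref{s:main}.

Now $\CB(\CE^-)$ is the zero locus both of $\CB(\CE_1)\to L$ and of $\CB(\CE_0)\to L'$. For $i=0,1$ we therefore have restriction and Gysin morphisms
\[
 \res_i\colon\sS(\CE_i)\lra\sS(\CE^-),\qquad \gys_i\colon\sS(\CE^-)\lra\sS(\CE_i)[2a].
\]

\begin{definition}
The \emph{cycle map} and its \emph{transpose} are
\[
 \theta=\gys_1\circ\res_0\colon\sS(\CE_0)\lra\sS(\CE_1)[2a],\qquad
 \theta'=\gys_0\circ\res_1\colon\sS(\CE_1)\lra\sS(\CE_0)[2a].
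\]
\end{definition}

Suppose that the modification is admissible, and let $x\in\BV$. Let $Z(x)\subset S$ be the zero locus of the section $\bar x$ of $L$. Over $Z(x)$ the element $x$ is a section of $\CE^-\subset\CE_0$, that is, a section $x_\et$ of $\CV$. Evaluation at $x$ is restriction to a closed section of $\CB(\CE_1)$. Hence $\theta_x=\ev_x\circ\theta$ is the composite
\begin{equation}\label{thetax}
 \sS(\CE_0)\xrightarrow{\ \phi\mapsto\phi(x_\et)\ }R_{Z(x)}\xrightarrow{\ \bar x^*\gys\ }R[2a].
\end{equation}
Applied to the modification $\CE_0^r$ of $\BV^r\otimes\CO$, which has type $ar$, this recovers Definition~\ref{defcycle}.

\begin{lemma}\label{easy}
{\rm(i)} The morphism $\theta$ commutes with every linear automorphism of $\CE_1$ which preserves $\CE_0$.

{\rm(ii)} Let $f_0$ and $f_1$ be locally constant functions on $\CB(\CE_0)$ and $\CB(\CE_1)$ which agree on $\CB(\CE^-)$. Then $\theta\circ f_0=f_1\circ\theta$.
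\end{lemma}

\begin{proof}
Both statements hold for $\res_0$ and for $\gys_1$ separately. For (i) one uses that $\gys$ is invariant under linear automorphisms of $L$.
\end{proof}

\begin{proposition}\label{composite}
For any modification of type $a$, the composite $\theta\circ\theta'$ is multiplication by $(-1)^ae(L)^2\in H^{4a}(S,R)$.
\end{proposition}

\begin{proof}
We have $\res_0\circ\gys_0=e(L')=(-1)^ae(L)$ and $\gys_1\circ\res_1=e(L)$.
\end{proof}

\section{The Fourier transform}\label{s:fourier}

Let $\BA$ be the total space of $\CO(\infty)/\CO$, an affine line over $C$. Taking polar parts defines an $F$-torsor
\[
 \kappa\colon\CB(\CO(\infty))\lra\BA .
\]
Let $\CL_\psi$ be the local system of rank one on $\BA$ whose sections are the locally constant functions $u$ on this torsor with $u(t+s)=\psi(s)u(t)$ for $s\in F$. The next lemma is due to Ramero \cite{Ra}; we include a proof.

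\begin{lemma}\label{ramero}
$R\Gamma_c(\BA,\CL_\psi)=0$.
\end{lemma}

\begin{proof}
The sheaf $\kappa_!R$ carries a smooth action of $F$, with stalks $\sS(F)$. Its coinvariants are $R$, and its $\psi$-twisted coinvariants are $\CL_\psi$. Since $F$ is a union of pro-$p$ groups, twisted coinvariants are filtered colimits of direct summands, and so commute with $R\Gamma_c$. Now $\CB(\CO(\infty))$ is a perfectoid open disc, so $R\Gamma_c(\BA,\kappa_!R)\simeq R[-2]$. The group $F$ acts on it by a character. This character is trivial, because the coinvariants are $R\Gamma_c(\BA,R)\simeq R[-2]$. As $\psi(s)-1$ is a unit for some $s$, the twisted coinvariants vanish.
\end{proof}

\begin{proposition}\label{key}
Let $\CE_0$ be an admissible modification of type $a$ over $S$. There exists $c\in H^0(S,R)$ such that, for all $x\in\BV$,
\[
 \ev_x\circ\theta\circ\sF_\CV=c\cdot\ev_x\circ\sF_\BV\circ\theta\colon\ \sS(\CE_0)\lra R[2a].
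\]
\end{proposition}

\begin{proof}
We construct one Gysin morphism and compute it in two ways.

Put $B=\CB(\CE^+)$. There are two exact sequences of $v$-sheaves over $S$,
\[
 0\lra\BV\lra B\lra L'\lra0,\qquad 0\lra\CV\lra B\overset f\lra L\lra0 .
\]
Integration along the fibers of the $\CV$-torsor $f$, for the self-dual measure, is a map $f_!R\to R$. Composing it with $\tr_L$, we obtain
\[
 \tr_B\colon R\Gamma_c(B/S,R)[2a]\lra R .
\]
This map is invariant under translation by sections of $B$. By \eqref{trgys} and the projection formula,
\begin{equation}\label{trB}
 \tr_B\circ R\Gamma_c(B/S,f^*\gys)=\int_\CV\colon\ \sS(\CE_0)\lra R .
\end{equation}

Let $Y=L\times_SB$. Through $B\to L'$ and \eqref{pairing} we get a map $Y\to\BA$, written $(y,\beta)\mapsto\langle y,\beta\rangle$. Let $\CL$ be the pull-back of $\CL_\psi$. It is the local system attached to the $F$-torsor
\[
 P=\{(y,\beta,t)\mid t\in\CB(\CO(\infty)),\ \kappa(t)=\langle y,\beta\rangle\}
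\]
over $Y$. For $z\in\BV$ and $\beta\in B$, the value $(z,\beta)$ of the bilinear form is a section of $\CO(\infty)$ with polar part $\langle\bar z,\beta\rangle$. So each $z\in\BV$ defines two automorphisms of the pair $(Y,P)$,
\[
 T_z(y,\beta,t)=(y,\beta+z,t),\qquad M_z(y,\beta,t)=\big(y+\bar z,\beta,t+(z,\beta)\big).
\]
They act by pull-back on
\[
 \CH=R\Gamma_c(Y/S,\CL)[2a].
\]

We first determine $\CH$. Let $\beta$ be a geometric point of $B$ outside the closed subspace $\BV$. Then $\langle\,\cdot\,,\beta\rangle$ is a non-zero linear form on $L$, and by Lemma~\ref{ramero} the compactly supported cohomology of $\CL$ on $L\times\{\beta\}$ vanishes. Over $L\times\BV$ the section $t=0$ trivializes $\CL$. Hence restriction to $L\times\BV$, followed by $\tr_L$, is an isomorphism
\[
 I\colon\CH\overset\sim\lra\sS(\CE_1)
\]
onto the constant sheaf with value $\sS(\BV)$. Under $I$, the operator $T_z^*$ becomes translation by $z$. Since $\tr_L$ is translation invariant, $M_z^*$ becomes multiplication by $\psi((z,\cdot\,))$.

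Next we integrate in the other direction. For $x\in\BV$, the section $t=(x,\beta)$ trivializes $\CL$ over the closed subspace $\{\bar x\}\times_S B$ of $Y$. Restriction to this subspace, followed by $\tr_B$, is a map
\[
 \lambda_x\colon\CH\lra R .
\]
By construction $\lambda_x=\lambda_0\circ M_x^*$ and $\lambda_0\circ T_z^*=\lambda_0$. Thus $\lambda_0\circ I^{-1}$ is a translation invariant linear map $\sS(\BV)\to H^0(S,R)$. It is therefore equal to $c\int_\BV$ for some $c\in H^0(S,R)$. It follows that
\begin{equation}\label{twoways}
 \lambda_x=c\cdot\ev_x\circ\sF_\BV\circ I .
\end{equation}

Finally, the zero locus of $\id\times f\colon Y\to L\times_SL$ is $\{0\}\times_S\CV$. We trivialize $\CL$ over it by the section $t=0$. We tensor $\gys\boxtimes f^*\gys$ with $\CL$ and apply $R\Gamma_c(Y/S,-)$. The result is a morphism
\[
 \varepsilon\colon\sS(\CE_0)\lra\CH[2a].
\]
In view of \eqref{twoways} it remains to prove that
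\begin{equation}\label{claim}
 I\circ\varepsilon=\theta,\qquad\lambda_x\circ\varepsilon=\theta_x\circ\sF_\CV .
\end{equation}

For the first identity we restrict to $L\times\BV$. It meets $\{0\}\times_S\CV$ in $\{0\}\times_S\CB(\CE^-)$, and there both trivializations of $\CL$ are given by $t=0$. So the restriction of $\varepsilon$ is $\res_0$, followed by the product of $R\Gamma_c(L/S,\gys)$ with $\gys_1$. By \eqref{trgys}, applying $\tr_L$ leaves $\gys_1\circ\res_0=\theta$.

For the second identity we restrict to $\{\bar x\}\times_SB$. It meets $\{0\}\times_S\CV$ in $\CV|_{Z(x)}$. At a point $v$ of this intersection the two trivializations of $\CL$ are given by $t=0$ and by $t=(x_\et,v)\in F$. So the restriction of $\varepsilon$ is the map
\[
 \sS(\CE_0)\lra R_{Z(x)}\otimes\sS(\CE_0),\qquad\phi\longmapsto\psi((x_\et,\cdot\,))\,\phi,
\]
followed by $\bar x^*\gys\otimes R\Gamma_c(B/S,f^*\gys)$. By \eqref{trB}, applying $\tr_B$ gives the map
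\[
 \phi\longmapsto\int_\CV\psi((x_\et,v))\,\phi(v)\,dv=(\sF_\CV\phi)(x_\et)
\]
to $R_{Z(x)}$, followed by $\bar x^*\gys$. By \eqref{thetax} this is $\theta_x\circ\sF_\CV$.
\end{proof}

We now prove Theorem~\ref{mainA}, together with a variant over $\Omega$ that will be needed in section~\ref{s:cusp}. Note that $H_r$ acts on the sheaf $\sS(\CE_0^r)$ over $\Omega$, because $\omega_V$ commutes with $G(F)$.

\begin{theorem}\label{equiv}
Let $V$ be a quadratic or hermitian representation of type $a$. Let $\mathsf H^i$ denote either $H^i(U,-)$, for a quasi-compact open $U\subset\BM_\infty$, or $H^i_c(\Omega,-)$. Then
\[
 \theta\colon\mathsf H^i(\sS(\CE_0^r))\lra\sS\big(\BV^r,\mathsf H^{i+2ar}(R)\big)
\]
is $H_r$-equivariant, and $\gamma(\BV^r)\,\theta\circ\sF_{V^r}=\gamma(V^r)\,\sF_{\BV^r}\circ\theta$.
\end{theorem}

\begin{proof}
The functor $\mathsf H^i$ commutes with direct sums of sheaves, and $\sS(\BV^r)$ is a free $R$-module. So $\mathsf H^{i}(\sS(\CE_1^r))=\sS(\BV^r,\mathsf H^i(R))$, and an element of this module is determined by its values. Proposition~\ref{key}, applied to $\CE_0^r$, therefore gives
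\[
 \theta\circ\sF_{V^r}=c\,\sF_{\BV^r}\circ\theta
\]
on cohomology. All maps here commute with multiplication by the locally constant function $c$.

By Lemma~\ref{easy}, $\theta$ commutes with the substitution $v\mapsto-v$ and with $\psi(q)$. The two relations \eqref{weil} now yield
\[
 c^2\theta=\theta,\qquad \gamma(V^r)\,\theta=c^3\gamma(\BV^r)\,\theta=c\,\gamma(\BV^r)\,\theta .
\]
This proves the formula for the Fourier transform.

It remains to check the generators in (W). A section of $(\CE^-)^r$ has the same Gram matrix in $\CV^r$ and in $\BV^r$. So $\theta$ commutes with $N$, by Lemma~\ref{easy}\,(ii). It commutes with the Fourier transform up to a unit, hence with $wNw^{-1}$. In the hermitian case it commutes with $\mathrm{GL}_r(F')$, by Lemma~\ref{easy}\,(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Over $\BM_\infty$ the sheaf $\sS(\CE_0^r)$ is constant with value $\sS(V^r)$. Apply Theorem~\ref{equiv} to $H^0(U,-)$ and use \eqref{thetax}.
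\end{proof}

\section{The boundary of the period domain}\label{s:boundary}

From now on we are in case (U) or (O). A geometric point of $\Fl$ with values in $C'$ is an isotropic line $l\subset\BV\otimes_FC'$; in case (U) it lies in a fixed eigenspace for $F'$. The modified $G$-bundle has trivial Kottwitz invariant, so it is trivial as soon as it is semistable, cf.~\cite[III.2]{FS}. Hence $\Omega$ is exactly the locus where $\CE_0$ is semistable.

Let $W(l)$ be the smallest $F$-subspace $W\subset\BV$ with $l\subset W\otimes_FC'$. In case (U) it is stable under $F'$, because $l$ is. In what follows an \emph{isotropic subspace} is a non-zero totally isotropic subspace of $\BV$, stable under $F'$ in case (U). For such a $W$, let $N_W\subset\sJ$ be the subgroup acting trivially on $W$ and on $W^\perp/W$. It is the unipotent radical of a proper parabolic subgroup.

\begin{lemma}\label{stalk}
The point $l$ lies outside $\Omega$ if and only if $W=W(l)$ is isotropic. In this case the stalk of $\sS(\CE_0^r)$ at $l$ is concentrated in degree $2r$, and $N_W$ acts trivially on it.
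\end{lemma}

\begin{proof}
Let $\CU$ be the saturation of $W\otimes\CO$ in $\CE^+$. It has degree $1$, and $\CE^+/\CU=(\BV/W)\otimes\CO$. Its slopes are non-negative, since it is generically generated by $W$. A map $\CU\to\CO$ is a linear form on $W$ which vanishes on $l$, and so it is zero by the minimality of $W$. Hence all slopes of $\CU$ are positive. As the degree is $1$, we get $\CU\simeq\CO(1/\dim_F W)$, which is stable.

Suppose that $\CE_0$ is not semistable. Its part of positive slope maps to zero in $\CE^+/\CU$. It is thus a subsheaf of $\CU$ of degree $\geq1$, and by stability it equals $\CU$. The bilinear form of $\CE_0$ restricts to a map $\CU\otimes\CU\to\CO$, which vanishes for reasons of slope. So $W$ is isotropic.

Conversely, let $W$ be isotropic. Then $W\otimes\CO\subset\CE^-$. Choose an element $u$ of the completion of $W\otimes\CO$ at $\infty$ which lifts a generator of $l$, and write $u=u_1+u_0+u_{-1}$ as in Definition~\ref{defmod}. Then $u_1$ generates $M_1$ and $u_0\in\xi M_0$. From $0=q(u)=(u_1,u_{-1})+q(u_0)$ we get $u_{-1}\in\xi^2M_{-1}$. So $\xi^{-1}u\in\widehat\CE_0$. It follows that $\CU\subset\CE_0$, and $\CE_0$ is not semistable.

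In this case $\CE_0/\CU^\perp=\CU^\vee$ has negative slope. The bundle $\CU^\perp/\CU\subset(W^\perp/W)\otimes\CO$ has full rank and degree $0$, so the inclusion is an equality. Since $H^1(\CU)=0$, there is a split exact sequence
\[
 0\lra\CB(\CU)^r\lra\CB(\CE_0^r)\lra(W^\perp/W)^r\lra0 .
\]
The first term is a perfectoid open polydisc of dimension $r$. So the stalk of $\sS(\CE_0^r)$ is isomorphic to $\sS((W^\perp/W)^r)[-2r]$. An element of $N_W$ acts trivially on the two outer terms, hence by translations in the fibers over $(W^\perp/W)^r$. The group $\CB(\CU)^r$ is connected, so translations act trivially on its compactly supported cohomology.
\end{proof}

The complex $\sS(\CE_0^r)$ descends to the quotient stack of $\Fl$ by $\sJ$. Therefore $\sJ$ acts smoothly on its compactly supported cohomology over any of the $\sJ$-stable subspaces below, cf.~\cite[V.1]{FS}. Call $t\in\sS(\sJ,\Zl)$ \emph{cuspidal} if $\int_{N_W}t(ng)\,dn=0$ for all $g\in\sJ$ and all isotropic $W$. Matrix coefficients of supercuspidal representations satisfy this condition.

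\begin{proposition}\label{boundary}
Let $k=\dim_F\BV$. If $t$ is cuspidal, then $t^k$ annihilates $H^*(\Fl\setminus\Omega,\sS(\CE_0^r))$.
\end{proposition}

\begin{proof}
Let $T_j$ be the profinite set of isotropic subspaces of $F$-dimension $j$. Let $\widetilde Z_j\subset T_j\times\Fl$ be the closed subspace of pairs $(W,l)$ with $l\subset W\otimes\CO$. It is proper over $\Fl$. Let $Z_j$ be the union of the images of the $\widetilde Z_i$ for $i\leq j$. By Lemma~\ref{stalk}, the $Z_j$ form a filtration of $\Fl\setminus\Omega$ by closed $\sJ$-stable subsets, with at most $k$ steps. It suffices to show that $t$ annihilates $H^i_c(Z_j\setminus Z_{j-1},\sS(\CE_0^r))$.

The fiber of $\widet\CE$-free notation aside, the fiber of $\widetilde Z_j$ over a geometric point $l$ of $Z_j\setminus Z_{j-1}$ is the single point $(W(l),l)$. By proper base change we may compute the cohomology on the preimage of $Z_j\setminus Z_{j-1}$ in $\widetilde Z_j$. Pushing forward to $T_j$, we write it as the module of sections of a $\sJ$-equivariant sheaf on $T_j$. The stalk at $W$ is the compactly supported cohomology of $\sS(\CE_0^r)$ on $\{l\mid W(l)=W\}$. The group $N_W$ acts trivially on this space and, by Lemma~\ref{stalk}, on the coefficient sheaf. So it acts trivially on the stalk.

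For a section $s$, the function $g\mapsto(gs)(W)$ is therefore left invariant under $N_W$. Hence $(ts)(W)=\int t(g)\,(gs)(W)\,dg=0$.
\end{proof}

\section{The supercuspidal part}\label{s:cusp}

\begin{proof}[Proof of Theorem \ref{mainB}]
We begin with some choices in characteristic zero, which do not depend on $m$. The groups $\sG$, $\sJ$ and $H_r$ have compact center, so the matrix coefficients of $\pi$, $\rho$ and $\tau$ have compact support. Integration puts $\omega_V$ and $\omega_V^\vee$ in duality, so the $\tau^\vee$-isotypic part of $\omega_V^\vee$ is $\pi^\vee\otimes\tau^\vee$. The same applies to $\BV$.

Choose $s\in\tau$ and $s^*\in\tau^\vee$ with $\langle s,s^*\rangle\neq0$. Choose $\Zl$-valued functions
\[
 \phi_0\in\pi\otimes s,\quad\phi_0^*\in\pi^\vee\otimes s^*\quad\text{on }V^r,\qquad
 \phi_1\in\rho\otimes s,\quad\phi_1^*\in\rho^\vee\otimes s^*\quad\text{on }\BV^r,
\]
with $\int\phi_0\phi_0^*\neq0$ and $\int\phi_1\phi_1^*\neq0$. Let $K\subset\sG$ be an open pro-$p$ subgroup which fixes $\phi_0$ and $\phi_0^*$. Define $\sG$-equivariant maps
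\[
 \sS(V^r,\Zl)\overset{\alpha}\lra\sS(\sG/K,\Zl)\overset{\alpha'}\lra\sS(V^r,\Zl),\qquad
 \alpha(\phi)(g)=\int\phi\cdot g\phi_0^*,\quad\alpha'(1_{gK})=g\phi_0 .
\]
The map $\alpha'\alpha$ vanishes on the complement of the $\tau$-isotypic part. By Schur orthogonality for $\pi$, on $\pi\otimes\tau$ it is a non-zero multiple of $\id\otimes\langle\,\cdot\,,s^*\rangle s$. By Schur orthogonality for $\tau$, we therefore have
\[
 \alpha'\alpha=\omega_V(e)
\]
for a suitable multiple $e$ of the function $h\mapsto\langle h^{-1}s,s^*\rangle$ on $H_r$. After multiplying $\phi_0^*$ by a power of $\ell$, we may assume that $e$ has values in $\Zl$. Then $\omega_\BV(e)\phi_1=c_1\phi_1$ with $0\neq c_1\in\Zl$. In the same way, a matrix coefficient of $\rho$ gives a cuspidal $t\in\sS(\sJ,\Zl)$ with $t\phi_1=c_2\phi_1$ and $0\neq c_2\in\Zl$.

Now let $R=\Zl/\ell^m$, and consider $\theta$ and $\theta'$ for the modification $\CE_0^r$ over all of $\Fl$. They are $\sJ$-equivariant. We view $\phi_1$ as a global section of $\sS(\CE_1^r)$ and put
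\[
 \eta=t^k\theta'(\phi_1)\in H^{2r}(\Fl,\sS(\CE_0^r)).
\]
Here $L=\CO(1)$ and $\dim\Fl=2r$, so $\int_\Fl e(L^r)^2$ is the degree $\delta\in\{1,2\}$ of $\Fl$. By Proposition~\ref{composite},
\[
 \int_\Fl\theta(\eta)=(-1)^r\delta\,c_2^k\,\phi_1\quad\text{in }\sS(\BV^r).
\]
By Proposition~\ref{boundary}, the class $\eta$ vanishes on $\Fl\setminus\Omega$. So it comes from a class $\eta_c\in H^{2r}_c(\Omega,\sS(\CE_0^r))$.

The sheaf $\sS(\CE_0^r)$ over $\Omega$ is the union of its invariants under open subgroups of $H_r$. Hence $H_r$ acts smoothly on its compactly supported cohomology, and $e$ acts there through the endomorphism $\alpha'\alpha$ of the sheaf. By Theorem~\ref{equiv},
\begin{equation}\label{almost}
 \int_\Omega\theta(\alpha'\alpha\,\eta_c)=\omega_\BV(e)\int_\Omega\theta(\eta_c)=c_3\,\phi_1,\qquad c_3=(-1)^r\delta\,c_1c_2^k .
\end{equation}

Let $p_K\colon\BM_K\to\Omega$ be the period map, which is \'etale. The sheaf on $\Omega$ attached to $\sS(\sG/K)$ is $p_{K!}R$. Thus $y=\alpha\,\eta_c$ is an element of $H^{2r}_c(\BM_K,R)$. By \eqref{thetax}, the morphism $\theta_x\circ\alpha'\colon p_{K!}R\to R[2r]$ is adjoint to the class $[Z(x,\phi_0)]\in H^{2r}(\BM_K,R)$. So \eqref{almost} says that
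\[
 \int_{\BM_K}y\cup[Z(x,\phi_0)]=c_3\,\phi_1(x)\qquad\text{for all }x\in\BV^r .
\]
The class $y$ comes from $H^{2r}_c(U_K,R)$ for some quasi-compact open $U_K\subset\BM_K$. Let $U\subset\BM_\infty$ be the preimage of $U_K$. Since $K$ is a pro-$p$ group, $H^{2r}(U_K,R)$ injects into $H^{2r}(U,R)$. Integrating against $\phi_1^*$, we obtain
\begin{equation}\label{final}
 \int_{U_K}y\cup\Theta(\phi_0\otimes\phi_1^*)\equiv c_3\int\phi_1\phi_1^*\pmod{\ell^m}.
\end{equation}
The right hand side is a non-zero element of $\Zl$ which does not depend on $m$. Therefore no power of $\ell$ annihilates the class of $\phi_0\otimes\phi_1^*$ in $\varprojlim_{U,m}H^{2r}(U,\Zl/\ell^m)$. This means that $\Theta$ is non-zero on the summand
\[
 \big((\pi\otimes\tau)\otimes(\rho^\vee\otimes\tau^\vee)\big)_{H_r}=\pi\boxtimes\rho^\vee .
\]
As this representation is irreducible, the theorem follows.
\end{proof}

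\begin{remark}\label{usual}
The class $\Theta(\phi_0\otimes\phi_1^*)$ is also non-zero as a linear form on the compactly supported $\ell$-adic cohomology of $\BM_K$. Indeed, $H^{2r+1}_c(\BM_K,\BZ_\ell)$ is a finitely generated smooth representation of $J$ by \cite[IX.3.1]{FS}, and so is its torsion submodule by \cite{DHKM}. This torsion is therefore killed by some power $\ell^\nu$. So $\ell^\nu y$ lifts to $H^{2r}_c(\BM_K,\BZ_\ell)\otimes\Zl$. For large $m$, the lift pairs non-trivially with our class, by \eqref{final}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{only}]
We use two results on the theta correspondence. The first is \cite[Ch.~3, IV.4]{MVW}. It says that the full theta lifts of an irreducible supercuspidal representation to the members of a Witt tower are irreducible or zero, and that exactly the first non-zero lift is supercuspidal. The cuspidal support of each later lift consists of the first lift and of characters of $\mathrm{GL}_1$. The second is the conservation relation \cite{SZ}. For an irreducible representation of $H_{r_0}$, the dimensions of first occurrence in the two Witt towers with the same parity of dimension (and the same discriminant in the quadratic case) add up to $4r_0+2$ in the hermitian case, and to $4r_0+4$ in the quadratic case. The spaces $V$ and $\BV$ lie in two such towers, because the class of $b$ in $H^1(F,G)=\BZ/2$ is the image of $\mu$, which is non-zero.

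The supercuspidal part of $(\omega_V\otimes\omega_\BV^\vee)_{H_r}$ is semisimple. By the first result, $\pi\boxtimes\rho^\vee$ occurs in it at most once, and only if $\pi$ and $\rho$ have the same non-zero lift $\tau$ to $H_r$. Comparing cuspidal supports, we see that $\pi$ and $\rho$ then have the same first non-zero lift $\tau_0$, on a group $H_{r_0}$ with $r_0\leq r$. The lifts of $\tau_0$ to $V$ and $\BV$ are the supercuspidal representations $\pi$ and $\rho$, so both are first occurrences. Hence $2n=4r_0+2$ in case (U), and $2n=4r_0+4$ in case (O). In both cases $r_0=r$, so $\tau$ is supercuspidal.

By Theorem~\ref{mainB}, the map $\Theta$ is injective on each summand $\pi\boxtimes\rho^\vee$. These summands are pairwise non-isomorphic, so $\Theta$ is injective on their sum.
\end{proof}

\end{document}
```

Typographical correction: in the proof of Proposition 5.2, the second paragraph should begin "The fiber of $\widetilde Z_j$ over a geometric point $l$ …". Delete the stray words `The fiber of $\widet\CE$-free notation aside,` before compiling.
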